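\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{assume}{Assumption}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\B{\mathcal{B}}
\newcommand\E{\mathcal{E}}
\newcommand\M{\mathcal{M}}
\newcommand\mm{\mathfrak{m}}
\newcommand\eps{\epsilon}
\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title[Quasiradial multipliers]{Quasiradial Fourier multipliers and the radial multiplier conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We characterize the $L^p$ bounded multipliers $m(a(\xi))$ whose cosphere $\{a=1\}$ has nonvanishing curvature. The characterization holds in the optimal range $1<p<\frac{2d}{d+1}$ when $d=2$, and in every dimension when the cosphere is an ellipsoid. In the remaining cases the range extends beyond $\frac{2(d+1)}{d+3}$. The proof removes the $\eps$-loss from known space-time estimates for $e^{ita(D)}$. For $d\ge3$, some of these estimates are taken from recent preprints.
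\end{abstract}
\maketitle

\section{Introduction}
We study the $L^p$ boundedness of the operators
$$T_m=m(a(D)),\qquad \M_mf=\sup_{t>0}|T_{m(\cdot/t)}f|$$
on $\R^d$, $d\ge2$. Here $m$ is a function on $(0,\infty)$, and $a$ is positive, smooth and homogeneous of degree one on $\R^d\setminus0$. As in \cite{Kim}, we impose one geometric condition.
\begin{assume}
The Gaussian curvature of $\Sigma=\{a=1\}$ vanishes nowhere.
\end{assume}

For $a(\xi)=|\xi|$ and $1<p<\frac{2d}{d+1}$, Garrig\'os and Seeger \cite{GS} showed that the boundedness of $T_m$ on radial $L^p$ functions is decided by the $L^p$ norms of the frequency localized kernels. The radial multiplier conjecture asserts the same on all of $L^p$. Heo, Nazarov and Seeger \cite{HNS} proved it for $d\ge4$ and $p<\frac{2(d-1)}{d+1}$, and Kim \cite{Kim} treated general $a$ in that range. For compactly supported radial multipliers, Cladek \cite{Cl} reached $p<36/29$ when $d=4$, and obtained restricted strong type bounds for $p<13/12$ when $d=3$. To our knowledge, no characterization was available in the plane for any $1<p<2$.

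We recall the necessary condition. Let $d\nu_d=(1+|r|)^{d-1}dr$ on $\R$, and put
$$[m]_{p,s}=\big\|(1+|\cdot|)^{-(d-1)/2}\,\widehat m\big\|_{L^{p,s}(\nu_d)}.$$
Fix a nonzero $\phi\in C_c^\infty(0,\infty)$. For $1<p<2$, Lee and Seeger \cite[Theorem 2.2]{LS} proved that $[\phi m]_{p,s}$ is comparable to the $L^{p,s}$ norm of the kernel of $T_{\phi m}$. Testing $T_m$ on dilates of a Schwartz function therefore gives
\begin{equation}\label{nec}
\sup_{t>0}\,[\phi\, m(t\cdot)]_{p,s}\les\|T_m\|_{L^p\to L^{p,s}}.
\end{equation}

Let $p_a$ be the exponent dual to
$$q_a=\begin{cases}
\frac{2d}{d-1}&\text{if $d=2$, or if $\Sigma$ is an ellipsoid},\\[2pt]
2+\frac{8}{3d-3}&\text{otherwise, if $d$ is odd},\\[2pt]
2+\frac{8}{3d-2-4/(d+1)}&\text{otherwise, if $d$ is even}.
\end{cases}$$
In the first case $p_a=\frac{2d}{d+1}$, and in all cases $p_a>\frac{2(d+1)}{d+3}$.

\begin{thm}\label{main}
Let $d\ge2$, $1<p<p_a$ and $p\le s\le\infty$. Then
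$$\|T_m\|_{L^p\to L^{p,s}}\simeq\sup_{t>0}\,[\phi\,m(t\cdot)]_{p,s}.$$
\end{thm}

\begin{thm}\label{max}
For the same exponents, and for $m$ supported in a fixed compact subset of $(0,\infty)$,
$$\|\M_m\|_{L^{p',s'}\to L^{p'}}\simeq\|T_m\|_{L^p\to L^{p,s}}\simeq[m]_{p,s}.$$
\end{thm}

Theorem \ref{main} contains the radial multiplier conjecture in every dimension. The exponent $\frac{2d}{d+1}$ cannot be improved, since for $p\ge\frac{2d}{d+1}$ the condition $[m]_{p,p}<\infty$ allows unbounded $m$.

What we prove is that two estimates with an $\eps$-loss, (A) and (B) of Section \ref{sec:adm}, imply the endpoint results. We then deduce (A) and (B) from the literature, as follows.
\begin{itemize}
\item The full range for $d=2$, and the range $p<\frac{2(d+1)}{d+3}$ for all $a$ and $d$, need only the published results \cite{BD,BHS,GWZ,GLMX}.
\item The full range for ellipsoids with $d\ge3$ uses the local smoothing theorem announced by OpenAI \cite{OAI} (see also \cite{Wexp}) and Temur's square function estimate \cite{Tem}, which builds on it.
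\item The remaining cases use the wave packet density estimates of Gan, He, Li and Wu \cite{GHLW} and of X.~Wang \cite{Wang}.
\end{itemize}
The results in the last two items are preprints. We use them in the form stated in Section \ref{sec:inputs} and have not checked their proofs.

We do not reach $\frac{2d}{d+1}$ for general $\Sigma$ when $d\ge3$. That range would contain the Bochner--Riesz conjecture for $\Sigma$. Our argument does reduce it to the local smoothing and reverse square function conjectures, with $\eps$-loss, for the cone over $\Sigma$.

The proof starts from the density decomposition of \cite{HNS}, which leads to sets in space-time of dimension at most one. In \cite{HNS,Kim}, distant points of such a set are nearly orthogonal because the wave kernel decays like $|t|^{-(d-1)/2}$, and this requires $d\ge4$. We show instead that, in every dimension, few wave packets pass through two distant points of the set. This lets us compare the energy near the set at consecutive scales with a constant $1+o(1)$. For a level set of height $\alpha$, the estimates with $\eps$-loss are then needed only at scales polynomial in $1/\alpha$, where the loss is harmless.

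The last principle underlies Tao's $\eps$-removal lemma \cite{Tao}, and the comparison of scales is a relative of Wolff's induction on scales \cite{Wolff}. The proof of Lemma \ref{lem:mult} follows the high--low decompositions of \cite{GWZ,GG}. Maldague and Ortiz \cite{MO} used related ideas to count tangencies of well-spaced circles. Condition (B) is modelled on the wave packet density of \cite{GHLW}.

\subsection*{Structure of the paper}
Section \ref{sec:model} reduces a model inequality to an $L^2$ estimate. Section \ref{sec:planks} contains the geometry, and Section \ref{sec:L2} proves the $L^2$ estimate. In Section \ref{sec:inputs} we verify (A) and (B). The last two sections deduce the theorems by the method of \cite{Kim}.

\subsection*{Notation}
We set $n=d-1$, and write $\xi=(\xi',\xi_d)$ and $z=(y,t)=(y',y_d,t)$. A point $x\in\R^d$ is identified with $(x,0)$. The exponent $N$ may be taken arbitrarily large. Implicit constants may depend on $a$, $\eps$, $N$, the exponents and fixed cutoffs. A constant $C$ appearing in an exponent does not depend on $\eps$.

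\section{A model inequality}\label{sec:model}

\begin{prop}\label{prop:model}
Let $q_a<q<\infty$ and $\beta\in C_c^\infty(\R^d\setminus0)$. Then
\begin{equation}\label{model}
\int_\R\big\|e^{ita(D)}\beta(D)f\big\|_q^q\,(1+|t|)^{-n(q/2-1)}\,dt\les\|f\|_q^q.
\end{equation}
\end{prop}

After rescaling, this contains the local smoothing estimate with a gain of exactly $1/q$ derivatives, for data whose frequencies lie in a dyadic annulus. This endpoint is listed as open for $d=2,3$ in \cite{GHLW}.

\subsection{Preliminary estimates}
By a partition of unity, a rotation and a dilation, we may assume that $0\le\beta\le1$ and that $\beta$ is supported in $\{\frac12\le\xi_d\le2,\ |\xi'|\le\xi_d/2\}$. Put $U(t)=e^{ita(D)}\beta(D)$. By stationary phase (see \cite[Section 2.1]{Kim}), its kernel satisfies
\begin{equation}\label{kernel}
|K_t(y)|\les |t|^{-n/2}\big(1+\dist(y,-t\nabla a(\Sigma))\big)^{-N},\qquad |t|\ge1.
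\end{equation}

The hypersurface $\Sigma$ is strictly convex, so $h(v)=a(v,1)$ has a positive definite Hessian on $\R^n$. Let $V$ be the unit ball of $\R^n$. Define
\begin{gather*}
\pi_vz=y'\cdot v+y_d+th(v),\qquad \pi_v'z=y'+t\nabla h(v),\\
|z|_{v,M}=\max\{|\pi_vz|,\,M^{-1/2}|\pi'_vz|_\infty\},\qquad
T_M(v)=\{z:|z|_{v,M}\le1,\ |t|\le M\}.
\end{gather*}
Thus $T_M(v)$ is a plank of dimensions $1\times M^{1/2}\times\dots\times M^{1/2}\times M$. For bounded $v,\tilde v$, Taylor's formula gives
\begin{equation}\label{taylor}
\begin{split}
|\pi_{\tilde v}z|&\les|\pi_vz|+|v-\tilde v|\,|\pi'_vz|+|v-\tilde v|^2|t|,\\
|\pi'_{\tilde v}z|&\les|\pi'_vz|+|v-\tilde v|\,|t|.
\end{split}
\end{equation}

A \emph{$(v,M)$-bump} is a function $b(\xi)=b_0(M^{1/2}(\xi'/\xi_d-v),\xi_d)$, where $b_0$ is supported in $V\times[\frac14,4]$ and has bounded derivatives. If $|t|\les M$, then $be^{ita}$ is a modulated bump, and integration by parts gives
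\begin{equation}\label{packet}
|\mathcal F^{-1}[be^{ita}](y)|\les M^{-n/2}(1+|z|_{v,M})^{-N}.
\end{equation}

Fix a real $\chi\in C_c^\infty(\frac14V)$ with $\|\chi\|_2=1$. Fix also $\eta\in C_c^\infty(\frac14,4)$ with $0\le\eta\le1$ and $\eta=1$ on $[\frac12,2]$. For $v\in V$, let $W_Mg(v,\cdot)$ be the function with Fourier transform
$$M^{n/4}\chi\big(M^{1/2}(\xi'/\xi_d-v)\big)\,\eta(\xi_d)\,\widehat g(\xi).$$
By Plancherel's theorem, $W_M:L^2(\R^d)\to L^2(V\times\R^d)$ satisfies
\begin{equation}\label{frame}
\|W_M\|\le1,\qquad W_M^*W_MU(t)=U(t).
\end{equation}

Let $\|g\|_{(\rho)}$ be the supremum of $\|b(D)g\|_\infty$ over all $(v,M)$-bumps with $|v|\le2$, $M\ge\rho$ and $\|b_0\|_{C^{10d}}\le1$. Then $\|g\|_{(\rho)}\les\|g\|_\infty$, and
\begin{equation}\label{sup}
|W_MU(t)g|\les M^{-n/4}\max(M,|t|)^{n/2}\,\|g\|_{(\rho)}\quad\text{if }\max(M,|t|)\ge\rho.
\end{equation}
For $|t|\le M$ this is immediate. For $|t|>M$, split the $(v,M)$-bump into $O((|t|/M)^{n/2})$ bumps of scale $|t|$.

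\subsection{Admissible exponents}\label{sec:adm}
For a function $F$ on $V\times\R^d$, set
$$\Delta_M(F)^2=\sup_{v\in V,\ x\in\R^d,\ \sigma\ge1}\ \frac1{\sigma M^n}\int_{|y-x|_{v,M}\le\sigma}|F(v,y)|^2\,dy.$$
We call $q\in(2,\infty)$ \emph{admissible} if the following hold in every rotated coordinate system, for all $\eps>0$, $M\ge2$ and $\beta\in C_c^\infty(\R^d\setminus0)$:
\begin{align}
\int_{-M}^M\|e^{ita(D)}\beta(D)f\|_q^q\,dt&\les M^{n(q/2-1)+\eps}\|f\|_q^q,\tag{A}\\
\int_{-M}^M\|e^{ita(D)}W_M^*F\|_q^q\,dt&\les M^{n(q/2-1)+\eps}\|F\|_2^2\,\Delta_M(F)^{q-2}.\tag{B}
\end{align}

\begin{prop}\label{prop:adm}
The infimum of the admissible exponents is at most $q_a$.
\end{prop}

We prove this in Section \ref{sec:inputs}. Until then we fix an admissible $q$, and prove \eqref{model} for all larger exponents.

\subsection{Reduction to a restricted weak type inequality}
The range $|t|\le1$ in \eqref{model} is trivial, and negative $t$ reduce to positive $t$ by conjugation and reflection. For $t\ge1$ put $u_f(z)=t^{-n/2}U(t)f(y)$. Then $|u_f|\les\|f\|_\infty$ by \eqref{kernel}. By real interpolation, it suffices to show that for every $0<\delta\le1$,
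\begin{equation}\label{rwt}
\int_{\{t\ge1,\ |u_f|>\alpha\}}t^n\,dz\les\alpha^{-q-\delta}\|f\|_2^2\qquad\text{whenever }\|f\|_\infty\le1.
\end{equation}
We may assume that $\alpha$ is small.

A \emph{configuration} is a finite set $E\subset\{t\ge1\}$ with at most one point in each unit lattice cube. Its mass is $\mm(E)=\sum_{z\in E}t_z^n$, where $t_z$ is the time coordinate of $z$. We must bound the mass of every configuration on which $|u_f|>\alpha$. We say that $E$ has \emph{density at most $u$} if $\#(E\cap Q)\le u\ell$ for every dyadic cube $Q\subset\{t\ge\ell\}$ of side $\ell\ge1$.

\begin{lem}\label{lem:low}
Let $\alpha$ be small and $\|f\|_\infty\le1$. If $E$ has density at most $2^d\alpha^{-q-2}$ and $|u_f|>\alpha/2$ on $E$, then $\mm(E)\les\alpha^{-q-\delta}\|f\|_2^2$.
\end{lem}

\subsection{The high density part}
Assume Lemma \ref{lem:low}, and let $|u_f|>\alpha$ on $E$. We show that $E$ has density at most $u=\alpha^{-q-2}$, so that \eqref{rwt} follows from the lemma.

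Otherwise, take a minimal dyadic cube $Q\subset\{t\ge\ell\}$ of side $\ell$ with $\#(E\cap Q)>u\ell$. Then $\ell^d>u$, and $E\cap Q$ has density at most $2^du$. Let $(y_Q,r)$ be the center of $Q$, and let $S$ be the $C\ell$-neighbourhood of $y_Q+r\nabla a(\Sigma)$. Then $|S|\les\ell r^n$. By \eqref{kernel}, the part of $f$ outside $S$ contributes $O(\ell^{-N})$ to $u_f$ on $Q$, which is less than $\alpha/2$. Applying the lemma to $f1_S$ and $E\cap Q$ gives
$$\alpha^{-q-2}\ell r^n\les\mm(E\cap Q)\les\alpha^{-q-1}\ell r^n.$$
This is impossible for small $\alpha$.

\subsection{The low density part}
Fix a small $\eps>0$. Let $Y_M(E)$ be the set of $(v,z)\in V\times\R^{d+1}$ such that
$$|t-t_0|\le M\quad\text{and}\quad|z-z_0|_{v,M}\le M^\eps\quad\text{for some }z_0=(y_0,t_0)\in E.$$
The energy of $g$ near $E$ at scale $M$ is
$$\E_M(E,g)=\frac1{2M}\int_{Y_M(E)}|W_MU(t)g(v,y)|^2\,dv\,dz.$$

\begin{lem}\label{lem:L2}
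There are $c,\eps_0>0$, depending only on $d$, with the following property. Let $\eps\le\eps_0$, and let $R$ be large in terms of $\eps$. If $E\subset\{t\ge R\}$ has density at most $R^{\eps_0}$ and $\|f\|_\infty\le1$, then
$$\E_R(E,f)\les\|f\|_2^2+R^{-c}\mm(E).$$
\end{lem}

This is the main estimate of the paper. It is proved in Section \ref{sec:L2}.

\begin{proof}[Proof of Lemma \ref{lem:low}]
Put $R=\alpha^{-A}$. We choose $A=A(d,q)$ so large that $2^d\alpha^{-q-2}\le R^{\eps_0}$ and $R^{-c/2}\le\alpha^{q+1}$.

Suppose that $\widehat g$ is supported in a fixed compact subset of $\R^d\setminus0$. For times of size $O(1)$, the propagator acts on $g$ by convolution with a Schwartz function. Hence, for a configuration $E'$ with times in an interval $I$,
\begin{equation}\label{sample}
\sum_{z\in E'}|e^{ita(D)}g(y)|^q\les\int_{I+[-1,1]}\|e^{ita(D)}g\|_q^q\,dt.
\end{equation}
Using this and (A) on dyadic time intervals, we see that $E\cap\{t<R^4\}$ has mass $\les\alpha^{-q}R^{C\eps}\|f\|_2^2$. So we may assume that $E\subset\{t\ge R^4\}$.

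Tile $\R^{d+1}$ by cubes of side $R/2$. Fix a cube $Q$ which meets $E$, and a time $r$ in its time interval. Set
\begin{gather*}
X=\{(v,y):|(y,r)-z_0|_{v,R}\le R^\eps\text{ for some }z_0\in E\cap Q\},\\
F_{Q,r}=1_X\,W_RU(r)f.
\end{gather*}
By \eqref{packet}, \eqref{frame} and \eqref{sup},
\begin{equation}\label{repro}
U(t)f(y)=e^{i(t-r)a(D)}W_R^*F_{Q,r}(y)+O(R^{-N}r^{n/2}),\qquad z\in E\cap Q.
\end{equation}

We claim that
\begin{equation}\label{Delta}
\Delta_R(F_{Q,r})^2\les R^{d\eps}(r/R)^n.
\end{equation}
On $X$, the variable $y$ is confined to a ball of radius $O(R)$. It is therefore enough to consider the boxes $P=\{|y-x_0|_{v,R}\le\sigma\}$ with $\sigma\les R$. Split the $(v,R)$-bump in $W_R$ into $O((r/R)^{n/2})$ bumps of scale $r$, with centers $\tilde v$. For $y\in P$ we have $|\pi_{\tilde v}(y-x_0)|\les\sigma$ and $|y'-x_0'|\les r^{1/2}$. So the set
$$\{x:|(y-x,r)|_{\tilde v,r}\le R^\eps\text{ for some }y\in P\}$$
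has measure $O(R^{d\eps}\sigma r^{n/2})$. Let $S$ be the union of these sets. By \eqref{packet}, the part of $f$ outside $S$ contributes $O(R^{-N}r^{n/2})$ to $W_RU(r)f(v,\cdot)$ on $P$. Plancherel's theorem for $f1_S$ now gives
$$\int_P|W_RU(r)f(v,y)|^2dy\les R^{n/2}|S|+R^{-N}r^n\les R^{d\eps}\sigma r^n,$$
and \eqref{Delta} follows.

Combining \eqref{repro}, \eqref{sample}, (B) and \eqref{Delta}, we get
$$\alpha^qr^{nq/2}\,\#(E\cap Q)\les R^{C\eps}r^{n(q/2-1)}\|F_{Q,r}\|_2^2.$$
That is, $\alpha^q\mm(E\cap Q)\les R^{C\eps}\|F_{Q,r}\|_2^2$. Average over $r$ and sum over $Q$. The sets of points $(v,y,r)$ that occur lie in $Y_R(E)$ and have bounded overlap. By Lemma \ref{lem:L2},
$$\alpha^q\mm(E)\les R^{C\eps}\E_R(E,f)\les R^{C\eps}\|f\|_2^2+R^{C\eps-c}\mm(E).$$
Choose $\eps$ with $C\eps\le\min(c/2,\delta/A)$. For small $\alpha$ the last term is absorbed by the left side, and the lemma follows.
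\end{proof}

\section{Counting planks}\label{sec:planks}
We use the decoupling theorem \cite{BD}, for general cones \cite{BHS}, with exponent $q_1=\frac{2(d+1)}{d-1}$. Let the points $v_\tau$ be $\delta$-separated and bounded. If $H_\tau$ has Fourier support in
$$\{(\xi,\lambda):\xi_d\simeq1,\ |\xi'/\xi_d-v_\tau|\les\delta,\ |\lambda-a(\xi)|\les\delta^2\},$$
then
\begin{equation}\label{dec}
\Big\|\sum_\tau H_\tau\Big\|_{q_1}^{q_1}\les\delta^{-2-\eps}\sum_\tau\|H_\tau\|_{q_1}^{q_1}.
\end{equation}

\subsection{The number of points in a typical plank}
Put $\gamma=\frac{d-1}{d+3}$, and note that $\gamma\ge\frac15$.

\begin{lem}\label{lem:mult}
Let $X\subset\R^{d+1}$ be finite. Suppose that each ball of radius $r\ge1$ contains at most $\mu r\max(1,rM^{-1/2})$ points of $X$. Then for $\kappa\ge1$,
$$\sum_{z\in X}\int_V\#\big(X\cap(z+\kappa T_M(v))\big)^\gamma\,dv\les M^\eps(\kappa^2\mu)^\gamma\,\#X.$$
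\end{lem}

\begin{proof}
Dilating $X$ by $1/\kappa$ replaces $\mu$ by $\kappa^2\mu$, so we may take $\kappa=1$. Let $p=1+\gamma$, so that $p'=q_1$. Choose a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-2,2]^{d+1}$ and with $\widehat\psi$ compactly supported. Put
$$\psi_v(z)=M^{-1-n/2}\psi(\pi_vz,M^{-1/2}\pi'_vz,t/M),$$
and let $\nu$ be the counting measure on $X$. On $z+T_M(v)$ we have $\psi_v*\nu\ge M^{-1-n/2}\#(X\cap(z+T_M(v)))$. Since
$$\|\psi_v*\nu\|_p^p=\sum_{z\in X}\int\psi_v(\cdot-z)(\psi_v*\nu)^\gamma,$$
it suffices to prove
\begin{equation}\label{multgoal}
\int_V\|\psi_v*\nu\|_p^p\,dv\les M^\eps(\mu M^{-1-n/2})^\gamma\,\#X.
\end{equation}

The coordinates of $\zeta=(\xi,\lambda)$ dual to $\pi_v$, $\pi'_v$ and $t$ are
$$\xi_d,\qquad\xi'-\xi_dv,\qquad\ell_v(\zeta)=\lambda-\xi_dh(v)-(\xi'-\xi_dv)\cdot\nabla h(v).$$
On the support of $\widehat{\psi_v}$ they are $O(1)$, $O(M^{-1/2})$ and $O(M^{-1})$, respectively. We decompose $\widehat{\psi_v}$ smoothly and dyadically, according to
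\begin{align*}
|(\xi_d,\xi'-\xi_dv)|&\simeq1/r,&&1\le r\le M,\\
|\xi'-\xi_dv|&\simeq1/w,&&\max(r,M^{1/2})\le w\le(rM)^{1/2}.
\end{align*}
For the last value of $r$, and for the last value of $w$, the sign $\simeq$ is replaced by $\les$. This produces $O(\log^2M)$ pieces $\psi_v^{r,w}$, each with $L^1$ norm $O(1)$.

Fix $r$ and $w$, and put $\delta=r/w$. Partition $V$ into caps $\tau$ of size $\delta$. For functions $G_v$ on $\R^{d+1}$, let $H_\tau=\int_\tau\psi^{r,w}_v*G_v\,dv$. Clearly $\|H_\tau\|_\infty\les\delta^n\sup_v\|G_v\|_\infty$.

For fixed $\zeta$, the set of $v\in\tau$ with $\widehat{\psi_v^{r,w}}(\zeta)\ne0$ has measure $O(\delta^{n-1}w/M)$. For the last value of $w$ this is trivial. For the other values, $\nabla_v\ell_v=-h''(v)(\xi'-\xi_dv)$ has size $\simeq1/w$ on this set, while $|\nabla_v^2\ell_v|\les1/r$. Hence the gradient is nearly constant on balls of radius a small multiple of $\delta$, and the condition $|\ell_v|\les1/M$ gives the bound. By the Cauchy--Schwarz inequality and Plancherel's theorem, we obtain an $L^2$ estimate for $H_\tau$. Interpolating it with the $L^\infty$ estimate gives
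$$\|H_\tau\|_{q_1}^{q_1}\les\delta^{n(q_1-2)}\,\delta^{n-1}\frac wM\int_\tau\|G_v\|_{q_1}^{q_1}dv=\delta^{n+2}\frac rM\int_\tau\|G_v\|_{q_1}^{q_1}dv.$$

If $\delta$ is small, then $|\xi_d|\simeq1/r$ and $|\xi'/\xi_d-v_\tau|\les\delta$ on the support of $\widehat{H_\tau}$. There we also have
$$|\lambda-\xi_dh(\xi'/\xi_d)|\les M^{-1}+\delta^2/r\les\delta^2/r.$$
So \eqref{dec} applies after a dilation, separately for the two signs of $\xi_d$. If $\delta\simeq1$, the triangle inequality suffices. By duality,
$$\int_V\|\psi_v^{r,w}*g\|_p^p\,dv\les M^\eps(\delta^nr/M)^\gamma\|g\|_p^p.$$

We may replace $\nu$ by $g=\nu*\Phi_r$, where $\Phi_r=r^{-n-2}\Phi(\cdot/r)$ and the Schwartz function $\Phi$ has $\widehat\Phi=1$ on a large ball. Then $\|g\|_1\les\#X$ and $\|g\|_\infty\les\mu r^{-n-1}\max(1,rM^{-1/2})$. Since $w\ge\max(r,M^{1/2})$,
$$\frac{\delta^nr}M\,\|g\|_\infty\les\frac{\mu\max(1,rM^{-1/2})}{Mw^n}\les\mu M^{-1-n/2}.$$
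Summing over the pieces proves \eqref{multgoal}.
\end{proof}

\subsection{Planks along a cone or a hyperplane}
For a set of dimension at most one, we now discard a few directions at each point. The remaining planks occupy only a small part of any light cone or null hyperplane.

\begin{lem}\label{lem:geom}
Let $\kappa\ge1$, and let $X$ be a finite subset of a cube of side $M$. Suppose that each ball of radius $r\ge1$ contains at most $\kappa r$ points of $X$. Put $\omega=\kappa^{3d}M^{-1/400}$. Then there are sets $\B_z\subset V$, $z\in X$, with $\sum_z|\B_z|\les\omega\,\#X$ and with the following two properties.

{\rm(i)} Let $z_0\in\R^{d+1}$. The set of $v\in V$ for which some $z\in X$ satisfies
$$v\notin\B_z,\qquad|z-z_0|_{v,M}\le\kappa,\qquad M/\kappa\le|t_z-t_0|\le\kappa M$$
has measure $O(\omega)$.

{\rm(ii)} Let $v\in V$, $|v_0-v|\le M^{-1/2}$ and $\lambda\in\R$. The set of $x\in\R^d$ with $\pi_{v_0}x=\lambda$ for which some $z\in X$ satisfies $v\notin\B_z$ and $|x-z|_{v,M}\le\kappa$ has $n$-dimensional measure $O(\omega M^n)$.
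\end{lem}

\begin{proof}
We may assume that $M$ is large. For $z\in X$, let $Q_\rho(z)$ be the dyadic cube of side $\rho$ containing $z$. Choose a dyadic $\rho\in[M^{1/16},M^{3/4}]$ which maximizes $\#(X\cap Q_\rho(z))/\rho$. Let $k$ be the dyadic number with $k\le\#(X\cap Q_\rho(z))<2k$. This divides $X$ into $O(\log^2(\kappa M))$ classes $(\rho,k)$, which we treat separately. Fix a class, and let $\mathcal Q$ be the family of the cubes $Q_\rho(z)$ of its points. By maximality, $k\ges\rho M^{-1/16}$.

Consider a dyadic cube of side $r\rho$, $r\ge1$, which contains a member of $\mathcal Q$. If $r\rho\le M^{3/4}$, maximality shows that it has at most $2rk$ points of $X$, and hence at most $2r$ members of $\mathcal Q$. In any case it has $O(\kappa r\rho/k)=O(\kappa M^{1/16}r)$ members. So the centers of the cubes in $\mathcal Q$, dilated by $1/\rho$, satisfy the hypothesis of Lemma \ref{lem:mult} at scale $M/\rho$, with
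$$\mu\les\kappa\max\{1,\ M^{1/16}\min(1,\rho^{1/2}M^{-1/4})\}.$$
Put $J=\min(\rho,M/\rho)^{1/2}$. If $\rho\le M^{3/8}$, then $\mu\les\kappa$ and $J\ge M^{1/32}$. Otherwise $\mu\les\kappa M^{1/16}$ and $J\ge M^{1/8}$. In both cases $\mu\les\kappa M^{-1/32}J$.

Let $\Lambda=M^{-1/64}J$, and let $C_1$ be a large constant. For $z$ in the class, let $\B_z$ consist of those $v$ for which the plank
$$(\text{center of }Q_\rho(z))+C_1\kappa\rho\,T_{M/\rho}(v)$$
contains more than $\Lambda$ centers of cubes in $\mathcal Q$. By Lemma \ref{lem:mult} and Chebyshev's inequality, the sum of $|\B_z|$ over the class is
$$\les k\,\#\mathcal Q\cdot M^\eps(\kappa^3M^{-1/64})^\gamma\les\kappa^3M^{\eps-1/320}\,\#X.$$

For (i), cover $V$ by $O((M/\rho)^{n/2})$ caps of size $(\rho/M)^{1/2}$. Suppose that $(z,v)$ and $(z_*,v_*)$ both satisfy the conditions of (i), where $z,z_*$ are in the class and $v,v_*$ are in the same cap. By \eqref{taylor}, $z-z_*\in C\kappa\rho T_{M/\rho}(v_*)$. Since $v_*\notin\B_{z_*}$, at most $\Lambda$ cubes of $\mathcal Q$ occur for this cap. For one cube, the conditions $|\pi'_v(z-z_0)|\les\kappa M^{1/2}$ and $|t_z-t_0|\ge M/\kappa$ confine $\nabla h(v)$, and hence $v$, to a set of diameter $O(\kappa^2\max(M^{1/2},\rho)/M)$. The total measure is therefore
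$$\les(M/\rho)^{n/2}\,\Lambda\,\kappa^{2n}\Big(\frac{\max(M^{1/2},\rho)}M\Big)^n=\kappa^{2n}\Lambda J^{-n}\le\kappa^{2n}M^{-1/64}.$$

For (ii), parametrize the hyperplane by $x'$. The relevant $x'$ lie in a ball of radius $O(\kappa M)$. Cover this ball by $O(\kappa^n(M/\rho)^{n/2})$ cells of side $(\rho M)^{1/2}$. If $x'$ and $x_*'$ are in the same cell, then $|\pi_v(x-x_*)|\les\rho^{1/2}$. So the corresponding points of the class satisfy $z-z_*\in C\kappa\rho T_{M/\rho}(v)$. Again at most $\Lambda$ cubes of $\mathcal Q$ occur for each cell. Each cube confines $x'$ to a set of diameter $O(\kappa\max(M^{1/2},\rho))$. The total measure is $O(\kappa^{2n}\Lambda J^{-n}M^n)$.

Summing over the classes completes the proof.
\end{proof}

\section{Proof of Lemma \ref{lem:L2}}\label{sec:L2}
Put $M_j=R^{(1+\eps)^j}$ for $j\ge0$, and $E_i=E\cap\{M_i\le t<M_{i+1}\}$.

Fix $i$, and let $M=M_j$ with $j\le i+2$. Then $M_i\ge M^{1-2\eps}$. So a ball of radius $1\le r\les M$ contains $O(M^{C\eps_0}r)$ points of $E_i$. Tile $\R^{d+1}$ by cubes of side $M$, and apply Lemma \ref{lem:geom} to the part of $E_i$ in each cube, with $\kappa=M^{C\eps_0}$. This gives sets $\B_z=\B_z^M$ for $z\in E_i$.

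All losses below are of the form $M^{O(\eps_0)}$. We set $c=1/800$, and choose $\eps_0$ so small that these losses, multiplied by $\omega$, are at most $M^{-c}$.

\subsection{Passing to the next scale}
In this subsection $g\in L^2$ satisfies $\|g\|_{(M_i/2)}\les1$. Let $M=M_j$ and $M'=M_{j+1}$, where $j\le i+1$. For times $t,t'$ with $|t-t'|\le M'-M$, set
\begin{align*}
E_i(t)&=\{z_0\in E_i:|t_0-t|\le M\},\\
X(t,t')&=\{(v',y'):|(y',t')-z_0|_{v',M'}\le M'^{\eps}\text{ for some }z_0\in E_i(t)\}.
\end{align*}
(In this subsection primes refer to the scale $M'$, so $y'\in\R^d$.) Let $Y(t)$ be the slice of $Y_M(E_i)$ at time $t$. We claim that
\begin{equation}\label{bessel}
\int_{Y(t)}|W_MU(t)g|^2\le\Big(1+\frac1M\Big)\int_{X(t,t')}|W_{M'}U(t')g|^2+O\big(M^{-N}\mm(E_i(t))\big).
\end{equation}

By \eqref{frame}, $W_MU(t)g=S\,W_{M'}U(t')g$, where
$$S=W_Me^{i(t-t')a(D)}W_{M'}^*$$
is a contraction on $L^2$. Split $W_{M'}U(t')g$ into its parts on and off $X(t,t')$. The kernel of $S$ vanishes unless $|v-v'|\le M^{-1/2}$, and by \eqref{packet} it decays rapidly in $|z-z'|_{v',M'}$.

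Suppose that $(v,y)\in Y(t)$ is associated with $z_0\in E_i(t)$. For $v'$ as above, \eqref{taylor} gives $|z-z_0|_{v',M'}\les M^\eps$, which is much smaller than $M'^\eps$. Hence $|z-z'|_{v',M'}\ge M'^\eps/2$ when $(v',y')\notin X(t,t')$. Also $|t'-t_0|\le M'$, so that \eqref{sup} applies. The part off $X(t,t')$ thus contributes $O(M^{-N}t_0^{n/2})$ at $(v,y)$. Now \eqref{bessel} follows from the inequality $(A+B)^2\le(1+M^{-1})A^2+(1+M)B^2$.

Next let $j\le i$. Average \eqref{bessel} over $t'$ and integrate in $t$. The result is
$$\E_M(E_i,g)\le\frac{1+M^{-1}}{4M(M'-M)}\int|W_{M'}U(t')g|^2\,\Theta(v',z')\,dv'dz'+O(M^{-N}\mm(E_i)).$$
Here $\Theta(v',z')$ is the measure of the set of $t$ with $|t-t'|\le M'-M$ and $(v',y')\in X(t,t')$. It vanishes off $Y_{M'}(E_i)$, and $\Theta\le2M'$ everywhere.

Call $(v',z')$ \emph{shared} if there are $z_0,z_1\in E_i$ with
$$|t_l-t'|\le M',\quad|z'-z_l|_{v',M'}\le M'^\eps\quad(l=0,1),\qquad|t_0-t_1|>M^{1-\eps}.$$
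At points which are not shared, $\Theta\le2M+M^{1-\eps}$. Therefore
\begin{equation}\label{step}
\begin{split}
\E_M(E_i,g)\le{}&(1+CM^{-\eps})\,\E_{M'}(E_i,g)\\
&+\frac CM\int_{\rm shared}|W_{M'}U(t')g|^2+O(M^{-N}\mm(E_i)).
\end{split}
\end{equation}

Let $(v',z')$ be shared. Then $|z_1-z_0|\les M'$, so $z_1$ lies in one of $O(1)$ cubes of side $M'$ near $z_0$. Let $\mathcal S_{z_0}$ be the union, over these cubes, of the sets in Lemma \ref{lem:geom}(i). Then either $v'\in\B_{z_1}^{M'}$ or $v'\in\mathcal S_{z_0}$. So the shared set is covered by the sets
$$\{(v',z'):v'\in\B_z^{M'}\cup\mathcal S_z,\ |t'-t_z|\le M',\ |z'-z|_{v',M'}\le M'^\eps\},\qquad z\in E_i.$$
For fixed $v'$, such a set has volume $O(M'^{1+n/2+d\eps})$. On it, \eqref{sup} gives
$$|W_{M'}U(t')g|^2\les M'^{-n/2}\max(M',t_z)^n.$$
The weight $\max(M',t_z)$ is essentially constant on each cube of side $M'$, and it is at most $M'^\eps t_z$. By Lemma \ref{lem:geom}, the middle term in \eqref{step} is
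$$\les M'^{C\eps}\sum_{z\in E_i}\max(M',t_z)^n\,|\B^{M'}_z\cup\mathcal S_z|\les M'^{-c}\,\mm(E_i).$$
Since $\prod_j(1+CM_j^{-\eps})\les1$ and $\sum_jM_j^{-c}\les R^{-c}$, iteration gives
\begin{equation}\label{chain}
\E_R(E_i,g)\les\E_{M_{i+1}}(E_i,g)+R^{-c}\mm(E_i).
\end{equation}

Finally, use \eqref{bessel} with $j=i+1$ and $t'=0$. This is allowed because only times $|t|\le2M_{i+1}$ occur. With $M=M_{i+2}$, define
$$Z_i=\{(v,x):|x-z|_{v,M}\le M^\eps\text{ for some }z\in E_i\text{ with }v\notin\B_z^M\}.$$
The part of $\bigcup_tX(t,0)$ outside $Z_i$ has measure $O(M^{n/2+d\eps}\sum_z|\B_z^M|)$. Moreover, $|W_MU(0)g|^2\les M^{n/2}$ by \eqref{sup}. So this part contributes $O(M^{-c}\mm(E_i))$. Introduce the operator
$$\Pi_i=U(0)W_M^*1_{Z_i}W_MU(0),$$
which satisfies $0\le\Pi_i\le1$ on $L^2$. We have shown that
\begin{equation}\label{block}
\E_R(E_i,g)\les\langle\Pi_ig,g\rangle+R^{-c}\mm(E_i)\qquad\text{if }\|g\|_{(M_i/2)}\les1.
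\end{equation}

\subsection{Summing over $i$}
We first show that $\Pi_ig$ is nearly invisible at much larger scales. With $M=M_{i+2}$ as before,
\begin{equation}\label{invisible}
\|\Pi_ig\|_{(M^2)}\les M^{-c}\|g\|_{(M_i/2)}.
\end{equation}
Let $b$ be a normalized $(v_0,M_*)$-bump with $M_*\ge M^2$. Its product with $\beta$ and the $(v,M)$-bump of $W_M$ is again a $(v_0,M_*)$-bump. This product vanishes unless $|v-v_0|\le M^{-1/2}$. By \eqref{packet} and \eqref{sup},
$$|b(D)\Pi_ig(y)|\les\|g\|_{(M_i/2)}\sup_{|v-v_0|\le M^{-1/2}}\int_{(v,x)\in Z_i}\frac{M_*^{-n/2}\,dx}{(1+|y-x|_{v_0,M_*})^{10d}}.$$
Integrate first over the hyperplanes $\pi_{v_0}x=\lambda$. In such a hyperplane, the weight is essentially constant on balls of radius $M\le M_*^{1/2}$. Since $E_i\subset\{0\le t\le M\}$, each of these balls is affected by only $O(1)$ of the cubes of side $M$. By Lemma \ref{lem:geom}(ii), the set $\{x:(v,x)\in Z_i\}$ fills a fraction $O(M^{-c})$ of each ball. This proves \eqref{invisible}.

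Choose $k=k(\eps)$ with $(1+\eps)^{k-2}\ge3$, so that $M_{i+k}/2\ge M_{i+2}^2$. It suffices to sum over the indices $i$ in one residue class modulo $k$. For the first such index put $g_i=f$, and define recursively
$$g_{i+k}=g_i-\Pi_ig_i.$$
Since $0\le\Pi_i\le1$, we have $\|g_{i+k}\|_2^2\le\|g_i\|_2^2-\langle\Pi_ig_i,g_i\rangle$. Hence
\begin{equation}\label{energy}
\sum_i\langle\Pi_ig_i,g_i\rangle\le\|f\|_2^2.
\end{equation}
By \eqref{invisible},
$$\|g_i-f\|_{(M_i/2)}\les\sum_{l<i}M_{l+2}^{-c}\,\|g_l\|_{(M_l/2)},$$
where $l$ runs over the residue class. For large $R$, induction on $i$ shows that
$$\|g_i\|_{(M_i/2)}\les1,\qquad\|g_i-f\|_{(M_i/2)}\les R^{-c}.$$
The second bound and \eqref{sup} give $\E_R(E_i,f-g_i)\les R^{d\eps-2c}\mm(E_i)$. The first allows us to apply \eqref{block} to $g_i$. Thus
$$\E_R(E_i,f)\les\langle\Pi_ig_i,g_i\rangle+R^{-c}\mm(E_i).$$
Since $\E_R(E,f)\le\sum_i\E_R(E_i,f)$, the lemma follows from \eqref{energy}. \qed

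\section{Proof of Proposition \ref{prop:adm}}\label{sec:inputs}
Estimate (A) is the rescaled, frequency localized form of the local smoothing estimate with $\eps$-loss. It holds
\begin{itemize}
\item for $q=q_1$ and all $a$, by \cite{BD,BHS};
\item for $d=2$, $q=4$ and all $a$, by \cite{GWZ,GLMX};
\item for $q=\frac{2d}{d-1}$ and $a(\xi)=|\xi|$, by \cite{OAI};
\item for $q>q_a$ in the last two cases of the definition of $q_a$, by \cite{GHLW,Wang}.
\end{itemize}
If $\Sigma$ is an ellipsoid, then $a(\xi)=|A\xi|+b\cdot\xi$ with $A$ invertible. A linear change of variables reduces (A), and also \eqref{sq} below, to the case $a(\xi)=|\xi|$. It remains to prove (B) for these exponents.

Normalize $\Delta_M(F)=1$. Partition $V$ into caps $\theta$ of size $M^{-1/2}$, with centers $v_\theta$. For each $\theta$, tile $\R^d$ by boxes $T^\flat=\{|y-y_T|_{v_\theta,M}\le1\}$, and let $T=y_T+T_M(v_\theta)$. Put
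$$b_T=M^{-n/2}\int_\theta\int_{T^\flat}|F|^2\,dy\,dv.$$
Then $\sum_Tb_T=M^{-n/2}\|F\|_2^2$. For each $\theta$, each $x$ and each $\sigma\ge1$, summing over the planks of direction $\theta$ gives
\begin{equation}\label{frost}
\sum_{|y_T-x|_{v_\theta,M}\le\sigma}b_T\les\sigma.
\end{equation}
Take a Schwartz function $\varphi$ with $|\varphi|\ge1$ on $[-1,1]$ and with $\widehat\varphi$ compactly supported. Let $H_\theta=\varphi(t/M)\,e^{ita(D)}W_M^*(1_\theta F)$. Its Fourier support is as in \eqref{dec}, with $\delta=M^{-1/2}$. Integration by parts as in \eqref{packet} and the Cauchy--Schwarz inequality give
\begin{equation}\label{Htheta}
|H_\theta(z)|^2\les\sum_{T\text{ of direction }\theta}b_T\,\big(1+|z-y_T|_{v_\theta,M}+|t|/M\big)^{-N}.
\end{equation}
Estimate (B) follows from
\begin{equation}\label{Bgoal}
\Big\|\sum_\theta H_\theta\Big\|_q^q\les M^{n(q-1)/2+\eps}\sum_Tb_T.
\end{equation}

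\subsection{The decoupling exponent}
By \eqref{frost}, $b_T\les1$. So \eqref{Htheta} gives $\sum_\theta\|H_\theta\|_q^q\les M^{1+n/2}\sum_Tb_T$. For $q=q_1$ we have $n(q-1)/2=2+n/2$, and \eqref{Bgoal} follows from \eqref{dec}.

\subsection{The critical exponent}
Let $q=\frac{2d}{d-1}$. We use the reverse square function estimate for functions with the above Fourier supports:
\begin{equation}\label{sq}
\Big\|\sum_\theta H_\theta\Big\|_q\les M^\eps\Big\|\Big(\sum_\theta|H_\theta|^2\Big)^{1/2}\Big\|_q.
\end{equation}
For $d=2$ this is proved in \cite{GWZ} for the circular cone, and in \cite{GLMX,Mal} for general cones. For the round cone in all dimensions it is \cite[Theorem 1]{Tem}. We show that \eqref{sq} and (A) imply \eqref{Bgoal}. The randomization below is standard; compare \cite{Tem4}.

The weight in \eqref{Htheta} is dominated by a rapidly convergent sum of indicator functions of translates of $T$. Condition \eqref{frost} is preserved when all planks of one direction are translated together. It therefore suffices to deduce from \eqref{frost} that
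\begin{equation}\label{kakeya}
\Big\|\sum_Tb_T1_T\Big\|_{q/2}^{q/2}\les M^{n(q-1)/2+\eps}\sum_Tb_T.
\end{equation}
By localization, we may assume that $|y_T|\les M$ for all $T$.

Let $\widehat{\psi_T}(\xi)$ be $M^{n/2}e^{-iy_T\cdot\xi}$ times a nonnegative $(v_\theta,M)$-bump. If the bump has small enough support, then $|e^{ita(D)}\psi_T|\ges1$ on $T$. Apply (A) at scale $2M^2$ to $\sum_T\pm\,b_T^{1/2}e^{-iM^2a(D)}\psi_T$. By Khinchin's inequality, the left side of \eqref{kakeya} is
\begin{equation}\label{khin}
\les M^{2n(q/2-1)+\eps}\int G^{q/2},\qquad G=\sum_Tb_T\,|e^{-iM^2a(D)}\psi_T|^2.
\end{equation}
Clearly $\int G\les M^{n/2}\sum_Tb_T$.

We estimate $\int G^2$ by C\'ordoba's argument \cite{Cor}. Split each bump into bumps of scale $M^2$, centered at points $\tilde v\in M^{-1}\Z^n$. Write $\tilde v\sim\theta$ if $|\tilde v-v_\theta|\les M^{-1/2}$. The weights
$$w_{\tilde v}(x')=(1+M^{-1}|x'-M^2\nabla h(\tilde v)|)^{-N}$$
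have bounded sum, and $\int w_{\tilde v}\les M^n$. By \eqref{packet},
$$G(x)\les M^{-n}\sum_\theta\sum_{\tilde v\sim\theta}w_{\tilde v}(x')\sum_Tb_T\big(1+|\pi_{\tilde v}(x-y_T,-M^2)|\big)^{-N},$$
where $T$ has direction $\theta$. Apply the Cauchy--Schwarz inequality in $(\theta,\tilde v)$, and integrate in $x_d$ and then in $x'$. This gives
$$\int G^2\les M^{-n}\sum_\theta\sum_{T,T'}b_Tb_{T'}\sum_{\tilde v\sim\theta}\big(1+|\pi_{\tilde v}(y_T-y_{T'})|\big)^{-N}.$$
For $y=y_T-y_{T'}$, the function $\pi_{\tilde v}y$ is affine in $\tilde v$, and its gradient $y'$ has size $O(M)$. So the innermost sum is $O(M^{n/2}(1+|y|_{v_\theta,M})^{-1})$. By \eqref{frost},
$$\int G^2\les M^{-n/2}(\log M)\sum_Tb_T.$$
Since $2<q\le4$, H\"older's inequality gives
$$\int G^{q/2}\les M^{n/2-n(q/2-1)}(\log M)\sum_Tb_T.$$
Inserting this in \eqref{khin} proves \eqref{kakeya}.

\subsection{The remaining cases}
Let $g$ have Fourier support in a fixed sector of the unit annulus, and let $g=\sum g_T$ be its wave packet decomposition at scale $M$. The wave packet density of $g$ is defined by
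$$\mathcal D(g)^2=\sup\ |P|^{-1}\sum\|g_T\|_2^2.$$
The supremum is over caps $\tau$ of aperture $\delta\in[M^{-1/2},1]$ and boxes $P$ of dimensions $M\delta^2\times M\delta\times\dots\times M\delta$ with short side in the direction of $\tau$. The sum is over the packets with direction in $\tau$ and base in $P$. For $q>q_a$, the estimate
$$\|e^{ita(D)}g\|_{L^q(|z|\les M)}^q\les M^{n(q/2-1)+\eps}\|g\|_2^2\,\mathcal D(g)^{q-2}$$
is proved in \cite{GHLW} for odd $d$, and in \cite{Wang} for even $d\ge4$. Both papers treat all Fourier integral operators with positive conic curvature.

Take $g=W_M^*F$. Each $\|g_T\|_2^2$ is bounded by $M^{n/2}$ times a rapidly decaying weighted sum of the neighbouring $b_{T'}$. There are $O((\delta M^{1/2})^n)$ caps $\theta$ near $\tau$. For each of them, $P$ lies in a set $\{|y-x|_{v_\theta,M}\les M\delta^2\}$. By \eqref{frost},
$$\mathcal D(g)^2\les\frac{M^{n/2}\,(\delta M^{1/2})^n\,M\delta^2}{M\delta^2\,(M\delta)^n}=1.$$
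This proves (B) on cubes of side $M$. To sum over the cubes, split $F$ according to cubes of side $M$ in $y$ and use \eqref{packet}.

This completes the proofs of Propositions \ref{prop:adm} and \ref{prop:model}. \qed

\section{Proof of Theorem \ref{max}}
The remaining steps are those of \cite[Sections 4 and 5]{Kim}. We recall them to show that they impose no further restriction on $d$ or $p$. From now on $K_r$ is the kernel of $e^{ira(D)}\beta(D)$, where $\beta=1$ on $\{\frac14\le a\le4\}$.

By duality, Proposition \ref{prop:model} says that for $1<p<p_a$ the operator
$$SF=\int K_r*F(r,\cdot)\,(1+|r|)^{n/2}\,dr$$
maps $L^p(\nu_d\times dy)$ to $L^p$. By real interpolation it is also bounded on $L^{p,s}$. For $s\ge p$ we have, by \cite[Lemma 9.2]{HNS},
\begin{equation}\label{lor}
\|F\|_{L^{p,s}(\nu_d\times dy)}^p\les\int\|F(\cdot,y)\|_{L^{p,s}(\nu_d)}^p\,dy,
\end{equation}
and the same holds with counting measure in place of $dy$.

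Let $m$ be supported in $[\frac12,2]$; other compact supports only require a larger cutoff $\beta$. By Fourier inversion, $\int_1^2T_{m(\cdot/t)}g_t\,dt=SF$, where
$$F(r,y)=\frac{(1+|r|)^{-n/2}}{2\pi}\int_1^2t\,\widehat m(tr)\,g_t(y)\,dt.$$
Minkowski's inequality and \eqref{lor} give
$$\Big\|\int_1^2T_{m(\cdot/t)}g_t\,dt\Big\|_{L^{p,s}}\les[m]_{p,s}\,\Big\|\int_1^2|g_t|\,dt\Big\|_p.$$
By duality and Littlewood--Paley theory (see \cite{LRS} and \cite[Section 4.2]{Kim}), it follows that $\|\M_m\|_{L^{p',s'}\to L^{p'}}\les[m]_{p,s}$. The remaining inequalities follow from \eqref{nec} and duality. \qed

\section{Proof of Theorem \ref{main}}
In view of \eqref{nec}, only the upper bound is needed. Different choices of $\phi$ give comparable suprema \cite[Lemma 2.4]{GS}. So we may assume that $\phi$ is supported in $[\frac12,2]$ and that $\sum_k\phi(2^{-k}\cdot)^2=1$. Let $\kappa_k$ be the Fourier transform of $\phi\,m(2^k\cdot)$, and put
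$$A=\sup_k\,[\phi\,m(2^k\cdot)]_{p,s},\qquad\mathcal K^k=\frac1{2\pi}\int\kappa_k(r)K_r\,dr.$$

We use a theorem of Lee, Rogers and Seeger \cite[Theorem 4.2]{LRS}, in the form quoted in \cite[Section 5.2]{Kim}. It gives $\|T_m\|_{L^p\to L^{p,s}}\les A$, provided that for some $\eps>0$ and all $k\in\Z$, $l\ge0$, one can write $\mathcal K^k=\mathcal K'+\mathcal K''$ with the following properties.
\begin{enumerate}
\item $\mathcal K'$ is supported in $\{|x|\les2^l\}$, and $\|\widehat{\mathcal K'}\|_\infty\les A$.
\item If the functions $b_j$ are supported in distinct dyadic cubes of side $2^l$ and $\|b_j\|_2\le1$, then
$$\Big\|\mathcal K''*\sum_j\gamma_jb_j\Big\|_{L^{p,s}}\les A\,2^{-l\eps}\,2^{ld(\frac1p-\frac12)}\|\gamma\|_{\ell^p}.$$
\end{enumerate}

Since $p<\frac{2d}{d+1}$, H\"older's inequality gives $\|\kappa_k\|_1\les A$. Let $\mathcal K'$ be the part of $\mathcal K^k$ with $|r|\le2^l$, multiplied by a smooth cutoff to $\{|x|\le C2^l\}$ with $C$ large. Then (1) holds. By \eqref{kernel}, the error caused by the cutoff has $L^1$ norm $O(A2^{-lN})$, so it satisfies (2).

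For the part with $|r|>2^l$, consider the operator
$$\Gamma\mapsto\sum_j\int_{|r|>2^l}\Gamma(r,j)\,K_r*b_j\,(1+|r|)^{n/2}\,dr.$$
We equip its domain with the product of $\nu_d$ and counting measure. Fix $p_1$ with $p<p_1<p_a$. The bound for $S$ shows that this operator has norm $O(2^{ld(1/p_1-1/2)})$ on $L^{p_1}$.

By \eqref{kernel}, $K_r*b_j$ decays rapidly away from a shell of measure $O(|r|^n2^l)$. The Cauchy--Schwarz inequality and Plancherel's theorem then give $\|K_r*b_j\|_1\les|r|^{n/2}2^{l/2}$. So the norm on $L^1$ is $O(2^{l/2})$.

Since $d\ge2$, real interpolation gives the norm $O(2^{-l\eps}2^{ld(1/p-1/2)})$ on $L^{p,s}$, for some $\eps>0$. Taking $\Gamma(r,j)=(1+|r|)^{-n/2}\kappa_k(r)\gamma_j$ and using \eqref{lor} yields (2). \qed

\end{document}
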